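\documentclass[10pt,centertags]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pa}{\partial}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Stably Liouville graphs]{Bounded conductances and Poisson boundaries
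of nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a nonamenable graph of bounded degree, with no symmetry assumed.
We produce conductances, taking only two values, for which the space of
bounded harmonic functions is infinite dimensional. Hence every such graph is
quasi-isometric to a graph without the Liouville property. No weaker
isoperimetric inequality has this consequence. If the graph carries a harmonic
function whose increments are bounded above and away from zero, then a much
weaker inequality suffices to break the Liouville property, with conductances
arbitrarily close to $1$. This applies to a Cayley graph of the lamplighter
group over $\Z^2$, on which simple random walk is Liouville. Along the way we
cut an arbitrary nonamenable graph into connected blocks of bounded size, each
adjacent to as many children as we like and having at most one parent.
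\end{abstract}

\maketitle
\thispagestyle{empty}

On the rooted binary tree, simple random walk converges to an end. If $\nu_x$
is the law of this end for the walk started at $x$, then the bounded harmonic
functions are exactly the integrals
$$h_f(x)=\int f\,d\nu_x$$
of bounded Borel functions $f$ on the Cantor set of ends. Now add edges inside
each level, so that the levels become a family of expanders. The degrees stay
bounded, every finite set still has a boundary proportional to its size, and
the walk still escapes at linear speed. Yet Benjamini and Kozma \cite{BK10}
showed that every bounded harmonic function on the new graph is constant. The
horizontal edges make the walk forget which branch it took.

In general, let $X=(V,E)$ be an infinite connected graph of bounded degree. For
$A\subset V$, let $\pa A$ be the set of edges with exactly one end in $A$. The
graph is \emph{nonamenable} if there is $h>0$ with
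$\abs{\pa A}\geq h\abs{A}$ for all finite $A$. A \emph{conductance} is a
function $c:E\to(0,\infty)$, which we always assume bounded above and away from
zero. It defines the reversible walk which steps from $x$ to a neighbor $y$
with probability proportional to $c(xy)$. We call $(X,c)$ \emph{Liouville} if
all bounded harmonic functions of this walk are constant, that is, if its
Poisson boundary is trivial. When $c$ is not mentioned, $c=1$.

A nonamenable graph fails to be Liouville if it is a Cayley graph \cite{KV83},
if it is Gromov hyperbolic \cite{Anc88}, or if it is planar \cite{BS96}. The
example above shows that the extra structure cannot simply be dropped. However,
the Liouville property is fragile. Lyons \cite{Lyo87} discovered that it can be
destroyed by a bounded change of the conductances, and Benjamini \cite{Ben91}
showed that this happens even for graphs of polynomial growth. Let us call $X$
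\emph{stably Liouville} if every graph of bounded degree which is
quasi-isometric to $X$ is Liouville for every conductance. For instance $\Z^d$
is stably Liouville, by the Harnack inequality \cite{Del97}.

\begin{question*}
Can a nonamenable graph of bounded degree be stably Liouville?
\end{question*}

To our knowledge this question goes back to Benjamini and Kozma \cite{BK10}
(see also the notes \cite{Ben13}), and it has not been answered. Our first
result shows that the answer is no. There is even no need to change the graph.

\begin{theorem}[Nonamenable Graphs]\label{thm:main1}
Let $X$ be a connected graph of degree at most $D$ such that
$\abs{\pa A}\geq h\abs{A}$ for all finite $A$, where $h>0$. There are an
integer $N=N(D,h)$ and a conductance $c:E\to\set{1,N}$ for which the space of
bounded harmonic functions is infinite dimensional.
\end{theorem}

\begin{corollary}\label{cor:qi}
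Every nonamenable graph of bounded degree is quasi-isometric to a graph of
bounded degree on which simple random walk has nonconstant bounded harmonic
functions.
\end{corollary}

The hypothesis cannot be weakened at all, and $N$ has to depend on $h$.

\begin{theorem}[Sharpness]\label{thm:sharp}
There is an integer $D_0$ for which the following hold.
\begin{enumerate}
\item[a)] For every nonincreasing $\varphi:\mathbb N\to(0,1]$ tending to $0$,
there are $a>0$ and a stably Liouville graph of degree at most $D_0$ in which
$\abs{\pa A}\geq a\,\varphi(\abs A)\abs A$ for all finite nonempty $A$.
\item[b)] For every $N$ there is a nonamenable graph of degree at most $D_0$
which is Liouville for every conductance with values in $[1,N]$.
\end{enumerate}
\end{theorem}

Both limitations disappear when the graph has a preferred direction.

\begin{theorem}[Small Perturbations]\label{thm:main2}
Let $X$ be a connected graph of bounded degree. Suppose that $H:V\to\R$ is
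harmonic for simple random walk, and that $1\leq\abs{H(x)-H(y)}\leq L$ on every
edge $xy$. Suppose also that for some $a>0$ and $0\leq\beta<1$,
\begin{equation}\label{eq:iso}
\abs{\pa A}\geq \frac{a\abs A}{(1+\log\abs A)^{\beta}}
\quad\text{for all finite nonempty }A\subset V.
\end{equation}
Then for every $0<\kappa<1$ there is a conductance
$c:E\to\set{1-\kappa,1+\kappa}$ such that $(X,c)$ is not Liouville.
\end{theorem}

\begin{corollary}\label{cor:groups}
Let $\Gamma$ be a finitely generated group which maps onto $\Z$ and whose
Cayley graphs satisfy \eqref{eq:iso} with some $\beta<1$. Then the conclusion
of Theorem \ref{thm:main2} holds for some Cayley graph of $\Gamma$, and every
Cayley graph of $\Gamma$ is quasi-isometric to a non-Liouville graph of bounded
degree.
\end{corollary}

\begin{example}[Lamplighters]\label{ex:lamp}
Every finitely supported symmetric random walk on $\Z_2\wr\Z^2$ is Liouville
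\cite{KV83}. We shall see that Corollary \ref{cor:groups} applies to this
group. Thus a Liouville Cayley graph can lose the Liouville property under an
arbitrarily small perturbation of its conductances. We do not know of an
earlier example of this in print.
\end{example}

\begin{remark}
The conductances in Corollary \ref{cor:groups} are not $\Gamma$-invariant. We
do not settle the well known problem of whether the Liouville property of a
group depends on the finite symmetric generating measure. The example shows
that a proof of independence must use the invariance of the walks, and not only
the comparability of their Dirichlet forms.
\end{remark}

Our approach resembles the work of Connell and Muchnik \cite{CM07}, who
reverse the usual order of things. They fix a measure on the boundary of a
hyperbolic space and solve for a random walk having it as exit law. To do so
they build a positive series of sharply peaked functions, called spikes, which
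converges because each round leaves only a fixed fraction of the previous
remainder. The walk is then read off from the series. Their basis theorem
cannot be quoted here, since we have no group and no boundary, and our steps
must have length one. Our construction has a similar order and also uses a
positive series. For Theorem \ref{thm:main1} we first write down
\emph{profiles}, which are positive sums of spikes supported on thin random
trees. A geometric series shows that independent profiles hardly overlap. Only
then do we choose, for each profile, a walk whose Green function it dominates.
For Theorem \ref{thm:main2} the boundary $\set{H=\pm\infty}$ is again chosen
first, and the walk is found as a fixed point.

Several ingredients are borrowed. Gluing together walks with different
typical behavior is the mechanism of \cite{Lyo87}. The use of matchings and
flows to find trees in nonamenable graphs is due to Benjamini and Schramm
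\cite{BS97} and to Whyte \cite{Why99}. Counting percolation paths by an
operator norm goes back to \cite{BS96b}. We bound the Green function by Agmon's
method \cite{Agm82}, and averaging its square root recalls the fractional
moment method \cite{AM93}. In Theorem \ref{thm:main2}, the rule for choosing
$c$ resembles the optimality conditions of optimal design \cite{MT97}, and
isoperimetry is applied to level sets of the Green function as in \cite{BK05}.

The paper is arranged as follows. Section \ref{sec:background} fixes notation
and proves the gluing lemma. Section \ref{sec:blocks} constructs the blocks,
and Section \ref{sec:spikes} builds spikes and profiles out of them. In Section
\ref{sec:walk} we find the walks and prove Theorem \ref{thm:main1}. Theorems
\ref{thm:sharp} and \ref{thm:main2} are proved in Sections \ref{sec:sharp} and
\ref{sec:small}. The last section treats groups and the lamplighter example.

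\section{Background on networks}\label{sec:background}

\subsection{Green functions}
Throughout, $D$ bounds the degrees of $X$ and $o\in V$ is a base point. Put
$c(x)=\sum_{y\sim x}c(xy)$ and
\begin{align*}
\Lap_cf(x)&=\sum_{y\sim x}c(xy)\bigl(f(x)-f(y)\bigr),\\
\En_c(f,g)&=\sum_{xy\in E}c(xy)\bigl(f(x)-f(y)\bigr)\bigl(g(x)-g(y)\bigr),
\end{align*}
where each edge is counted once. If one of $f,g$ has finite support, then
$\En_c(f,g)=\sum_x g(x)\Lap_cf(x)$. Multiplying $c$ by a constant does not
change the walk.

The \emph{Green function} $G_c(x)$ is the expected number of visits to $x$ by
the walk started at $o$, divided by $c(x)$. For finite $\Omega\ni o$ let
$G_{c,\Omega}$ be the same quantity for the walk killed on leaving $\Omega$. It
is supported in $\Omega$ and characterized by
\begin{equation}\label{eq:green}
\En_c(G_{c,\Omega},f)=f(o)\quad\text{for all $f$ supported in }\Omega,
\end{equation}
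and it increases to $G_c$ as $\Omega$ exhausts $V$. If the walk is transient,
then $\Lap_cG_c=\one_o$ and $G_c$ is maximal at $o$. Since $\Lap_cG_c\geq0$,
\begin{equation}\label{eq:harnack}
G_c(y)\leq D\,\frac{\sup c}{\inf c}\,G_c(x)\quad\text{whenever }x\sim y.
\end{equation}

\subsection{Gluing}

\begin{lemma}\label{lem:glue}
Let $(c_i)_{i\in I}$ be a finite or countable family of transient conductances
with values in a common finite set $J$. Suppose there are pairwise disjoint
sets $A_i\subset V$ such that
$$\sum_{x\notin A_i}G_{c_i}(x)<\infty\quad\text{for every }i\in I.$$
Then there is a conductance $c$ with values in $J$ which has bounded harmonic
functions $(h_i)_{i\in I}$ that are linearly independent.
\end{lemma}

\begin{proof}
Let $A_i^\circ$ be the set of vertices of $A_i$ all of whose neighbors lie in
$A_i$. By \eqref{eq:harnack}, $G_{c_i}$ is summable outside $A_i^\circ$. Hence
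the $c_i$-walk $(X_n)$ started at $o$ almost surely stays in $A_i^\circ$ from
some time on. Let $p_i(x)$ be the probability that the $c_i$-walk started at
$x$ never leaves $A_i^\circ$. By the Markov property $\EE\,p_i(X_n)\to1$, so
$\sup p_i=1$.

Let $c=c_i$ on the edges with both ends in $A_i$, and give the remaining edges
any value in $J$. Let $h_i(x)$ be the probability that the $c$-walk started at
$x$ eventually stays in $A_i$. This is a bounded harmonic function. The
$c$-walk and the $c_i$-walk have the same transition probabilities on
$A_i^\circ$, so $h_i\geq p_i$. Also $\sum_ih_i\leq1$. Thus along a sequence of
vertices on which $h_i\to1$, every other $h_j$ tends to $0$. Linear
independence follows.
\end{proof}

\begin{remark}\label{rem:unweighted}
Suppose $c$ takes integer values. Replace each edge $e$ by $c(e)$ disjoint
paths of length two. The resulting graph has bounded degree and is
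quasi-isometric to $X$. Restriction to $V$ identifies its bounded harmonic
functions with those of $(X,c)$.
\end{remark}

\section{Blocks}\label{sec:blocks}

In this section and the next two, $X$ satisfies the hypotheses of Theorem
\ref{thm:main1}. Our aim here is the following proposition. When $h$ is large
in terms of vertex boundaries, single vertices can serve as blocks \cite{BS97}.
When $h$ is small, the difficulty is to get high branching from blocks which
are disjoint, connected and of bounded size.

\begin{proposition}\label{prop:blocks}
For every $K$ there is $b=b(D,h,K)$ with the following property. The set $V$
can be partitioned into connected \emph{blocks} of at most $b$ vertices, and to
each block one can assign $K$ other blocks, its \emph{children}, so that
\begin{enumerate}
\item each block is joined by an edge to each of its children, and
\item each block is a child of at most one block, its \emph{parent}.
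\end{enumerate}
\end{proposition}

We need a Markov chain on $X$ which dilutes mass.

\begin{lemma}\label{lem:Q}
There are $\rho=\rho(D,h)<1$ and a stochastic matrix $Q$ on $V$ such that
$Q(x,y)=0$ when $d(x,y)>1$, and $\sum_xQ(x,y)\leq\rho$ for all $y$. Moreover
every ball of radius $R$ has at least $\rho^{-R}$ vertices.
\end{lemma}

\begin{proof}
Let $n=\lceil D/h\rceil$ and $\rho=n/(n+1)$. The $1$-neighborhood of a finite
set $A$ has at least $(1+h/D)\abs A\geq\abs A/\rho$ vertices. This gives the
bound on balls. Take $n+1$ left copies and $n$ right copies of every vertex,
and join a left copy of $x$ to a right copy of $y$ when $d(x,y)\leq1$. This
bipartite graph is locally finite, and every finite set of left vertices has at
least as many neighbors as elements. By Hall's theorem there is a matching
covering all left vertices. Let $(n+1)Q(x,y)$ be the number of copies of $x$
which are matched to copies of $y$.
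\end{proof}

We also use the asymmetric Lov\'asz local lemma \cite[Chapter 19]{MR02}.
Consider finitely many events, each of probability at most $1/8$. Suppose each
one is independent of the collection of all the others, apart from a subfamily
whose probabilities sum to at most $1/4$. Then with positive probability none
of the events occurs. By compactness we obtain the following form.

\begin{lemma}\label{lem:LLL}
Consider countably many independent random variables, each taking finitely many
values, and countably many events, each determined by at most three of the
variables. Suppose that for every variable, the probabilities of the events
involving it sum to at most $1/12$. Then some assignment of values avoids all
of the events.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:blocks}]
Let $R$ be a large integer, and let $Z\subset V$ be maximal among sets whose
points are at mutual distance greater than $2R$. Assign each vertex to the
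nearest point of $Z$, breaking ties by a fixed enumeration of $Z$. The
resulting \emph{cell} $C_z$ contains $B(z,R)$ and is contained in $B(z,2R)$. It
also contains a geodesic from each of its points to $z$. So for $u,u'\in C_z$
we may fix a path $\pi(u,u')$ in $C_z$ from $u$ to $u'$ with at most $4R+1$
vertices. Put $m=\rho^{-R}$. Then
$$m\leq\abs{C_z}\leq(D+1)^{2R}.$$
Let $T$ be the least integer with $\rho^T(D+1)^{2R}\leq1/m$. Note that
$T=O(R)$.

For each $z\in Z$, independently, choose $s_z$ uniformly in $C_z$, and run $K$
independent $Q$-chains from $s_z$ for $T$ steps. These data form the random
variable $\xi_z$. Let $W_z$ be the set of vertices visited by the $K$ chains,
and call their final positions the \emph{tips} of $z$. The set $W_z$ is
connected and $\abs{W_z}\leq K(T+1)$. The column sums of $Q^t$ are at most
$\rho^t$. Hence for every vertex $v$ and every $y\in Z$,
\begin{align}
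\sum_{z\in Z}\PP(v\in W_z)
 &\leq \frac Km\sum_{t=0}^T\sum_{u\in V}Q^t(u,v)\leq\frac{K}{m(1-\rho)},
 \label{eq:traffic}\\
\sum_{u\in V}Q^T(u,C_y)&\leq\rho^T\abs{C_y}\leq\frac1m.\label{eq:tips}
\end{align}
By \eqref{eq:tips}, the expected total number of tips in any given cell is at
most $K/m$. Consider the following bad events, in which $z,z',y$ are distinct
points of $Z$.
\begin{enumerate}
\item[(i)] $W_z$ meets $W_{z'}$.
\item[(ii)] A tip of $z$ and a tip of $z'$ lie in the same cell.
\item[(iii)] Two tips of $z$ lie in the same cell, or one of them lies in
$C_z$.
\item[(iv)] A tip $e$ of $z$ lies in $C_y$, and $\pi(e,s_y)$ meets $W_{z'}$.
\end{enumerate}

Fix one variable and add up the probabilities of the events involving it. For
(i), condition on this variable and use \eqref{eq:traffic}; the sum is at most
$K^2(T+1)/(m(1-\rho))$. For (ii) it is at most $K^2/m$. For (iii), condition on
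$s_z$ and use \eqref{eq:tips}; the probability is at most $K^2/m$. For (iv)
there are three roles. Given $\xi_z$ and $\xi_y$, a path $\pi(e,s_y)$ meets on
average at most $(4R+1)K/(m(1-\rho))$ of the sets $W_{z'}$. A fixed $z$ gives
rise to at most $K$ such paths, and a fixed $y$ to at most $K/m$ on average.
This handles the first two roles. If $z'$ is fixed, then $W_{z'}$ meets at most
$K(T+1)$ cells, and each of them contains on average at most $K/m$ tips of
other points. So the sum in the third role is at most $K^2(T+1)/m$.

All of these bounds are $O(R\rho^R)$, with constants depending only on $D,h,K$.
We fix $R$ so large that their total is at most $1/12$. By Lemma \ref{lem:LLL}
we may fix values of the $\xi_z$ for which no bad event occurs.

Call $y$ a child of $z$ if a tip $e$ of $z$ lies in $C_y$. By (ii) and (iii),
each $z$ has $K$ children, all different from $z$, and each $y$ has at most one
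parent. The sets $W_z$ are disjoint by (i). If $y$ is a child of $z$, then
$\pi(e,s_y)$ runs from $W_z$ to $W_y$, and by (iv) it meets no other $W_{z'}$.
Choose a subpath which starts in $W_z$, ends in $W_y$, and has no interior
vertex in either set. Let $W'_y$ be the union of $W_y$ with the interior of
this subpath. If $y$ has no parent, let $W'_y=W_y$.

The vertices added to $W_y$ lie in $C_y$ and in none of the sets $W_z$.
Therefore the sets $W'_y$ are disjoint. They are connected and of bounded size,
and $W'_y$ is adjacent to $W'_z$ when $y$ is a child of $z$. Every vertex lies
within distance $4R$ of some $s_z$. Take the remaining vertices in order of
their distance from $\bigcup_yW'_y$, and put each in the same set as a neighbor
which is closer to this union. We obtain a partition into connected sets whose
diameters, and hence sizes, are bounded in terms of $D,h,K$.
\end{proof}

\section{Spikes}\label{sec:spikes}

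Fix the blocks given by Proposition \ref{prop:blocks} for $K=64$. For each
block which has a parent, fix one edge joining the two, and call it the
\emph{link} of the child. Each block is adjacent to at most $bD$ others. Put
$$\delta=\frac1{4bD}.$$

\begin{definition}
A \emph{selection} $\sigma$ is a choice of two children of every block. Let
$F_\sigma\subset E$ consist of the edges inside blocks together with the links
of the selected children. A \emph{spike} is the indicator function of a
connected component of $(V,F_\sigma)$. Let $d_\sigma(x)$ be the least number of
edges outside $F_\sigma$ on a path from $o$ to $x$. It is constant on each
component $\mathcal C$. The \emph{profile} of $\sigma$ is the positive sum of
spikes
$$w_\sigma=\sum_{\mathcal C}\delta^{\,d_\sigma(\mathcal C)}\,\one_{\mathcal C}
=\delta^{\,d_\sigma}.$$
\end{definition}

The spikes have to be thick enough to carry a current to infinity, and thin
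enough to miss those of another selection. These are the two lemmas of this
section.

\begin{lemma}\label{lem:hardy}
There is $C_0=C_0(D,h)$ such that for every selection $\sigma$ and every
finitely supported $f$,
$$\sum_{x\in V}f(x)^2\leq C_0\sum_{xy\in F_\sigma}\bigl(f(x)-f(y)\bigr)^2 .$$
\end{lemma}

\begin{proof}
Choose a vertex $v_B$ in each block $B$ and put $g(B)=f(v_B)$. Let $Sg(B)$ be
the average of $g$ over the two selected children of $B$. Since a block has at
most one parent, $\norm{Sg}_2^2\leq\frac12\norm g_2^2$. Hence
$\norm g_2\leq4\norm{g-Sg}_2$.

If $B'$ is a selected child of $B$, then $g(B)-g(B')$ is a sum of at most $2b$
increments of $f$ along edges of $F_\sigma$ in $B\cup B'$. If $x\in B$, then
$f(x)-g(B)$ is a sum of at most $b$ increments along edges inside $B$. Each
edge occurs in a bounded number of these sums, so the Cauchy--Schwarz
inequality finishes the proof.
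\end{proof}

\begin{lemma}\label{lem:thin}
Let $\sigma$ be random, with each block selecting two of its children uniformly
and independently of the other blocks. Then
$$\sum_{x\in V}\bigl(\EE\,w_\sigma(x)\bigr)^2\leq16\,b .$$
\end{lemma}

\begin{proof}
The profile is constant on blocks. Let $B_o$ be the block of $o$. By a
\emph{route} we mean a sequence of distinct blocks starting at $B_o$, in which
each step carries one of three labels. A step labeled \emph{down} goes to a
child, a step labeled \emph{up} goes to the parent, and a step labeled
\emph{jump} goes to any adjacent block. A route is \emph{open} if the child
involved in each of its up and down steps is selected.

Take a path from $o$ to $x\in B$ with $d_\sigma(x)$ edges outside $F_\sigma$.
Project it to the blocks and erase loops. This gives an open route to $B$ with
at most $d_\sigma(x)$ jumps. Hence
$$w_\sigma(B)\leq\sum_{\text{routes $\gamma$ to }B}
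\delta^{\,\#\text{jumps of }\gamma}\;\one_{\set{\gamma\text{ is open}}}.$$
The up and down steps of a route involve distinct children. A given child is
selected with probability $1/32$. Two given children of the same parent are
both selected with probability $2/(64\cdot63)\leq32^{-2}$, and three never are.
So a route with $j$ up or down steps is open with probability at most
$32^{-j}$.

Let $I$ be the matrix with $I(B,B')=1$ if $B'$ is a child of $B$, and $0$
otherwise. Let $J$ be the adjacency matrix of the blocks. We have shown that
$$\EE\,w_\sigma(B)\leq\sum_{n\geq0}P^n(B_o,B),\qquad\text{where}\quad
P=\tfrac1{32}(I+I^*)+\delta J .$$
Each row of $I$ has $64$ ones and each column has at most one, so its norm on
$\ell^2$ is at most $8$. Also $\norm J\leq bD$. Thus
$\norm P\leq\frac12+\frac14$, and each term of the series has at most $3/4$ of
the $\ell^2$ norm of the one before. The sum has norm at most $4$ as a function
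on blocks, and each block has at most $b$ vertices.
\end{proof}

\section{Existence of a walk for a given profile}\label{sec:walk}

Fix an integer $N\geq C_0D\delta^{-2}$, depending only on $D$ and $h$. For a
selection $\sigma$, let $c_\sigma$ be equal to $1$ on $F_\sigma$ and to $1/N$
on all other edges.

\begin{proposition}\label{prop:walk}
For every selection $\sigma$ we have $G_{c_\sigma}\leq2C_0\,w_\sigma^2$. In
particular $c_\sigma$ is transient.
\end{proposition}

\begin{proof}
Write $c=c_\sigma$. Let $\Omega\ni o$ be finite, and put $G=G_{c,\Omega}$,
$\psi=w_\sigma^{-2}$ and $f=\psi G$. Expanding the squares edge by edge gives
$$\En_c(f,f)=\En_c(G,\psi^2G)
+\sum_{xy\in E}c(xy)\,G(x)G(y)\bigl(\psi(x)-\psi(y)\bigr)^2 .$$
Since $\psi(o)=1$, the first term equals $f(o)$ by \eqref{eq:green}, and so it
is at most $\norm f_2$. The edges of $F_\sigma$ contribute nothing to the sum,
because $\psi$ is constant along them. Across any other edge $d_\sigma$ changes
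by at most $1$, so
$(\psi(x)-\psi(y))^2\leq\delta^{-2}\psi(x)\psi(y)$. Hence the sum is at most
$$\frac1{N\delta^2}\sum_{xy\in E}f(x)f(y)\leq\frac{D}{2N\delta^2}\norm f_2^2
\leq\frac{\norm f_2^2}{2C_0}.$$
On the other hand $\En_c(f,f)\geq\norm f_2^2/C_0$ by Lemma \ref{lem:hardy}. It
follows that $\norm f_2\leq2C_0$, and so $G\leq2C_0w_\sigma^2$. Now let
$\Omega$ exhaust $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $\sigma_1,\sigma_2,\dots$ be independent random selections as in Lemma
\ref{lem:thin}. Write $w_i=w_{\sigma_i}$ and $c_i=c_{\sigma_i}$. For $i\neq j$,
$$\EE\sum_xw_i(x)w_j(x)=\sum_x\bigl(\EE\,w_1(x)\bigr)^2\leq16\,b.$$
Therefore, almost surely,
\begin{equation}\label{eq:overlap}
\sum_{j\neq i}2^{-j}\sum_xw_i(x)w_j(x)<\infty\quad\text{for every }i.
\end{equation}
Fix selections for which this holds. The sets
$$A_i=\set{x\in V:\ 2^{-i}w_i(x)>2^{-j}w_j(x)\text{ for all }j\neq i}$$
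are pairwise disjoint. If $x\notin A_i$, then $w_i(x)\leq2^{i-j}w_j(x)$ for
some $j\neq i$. By Proposition \ref{prop:walk},
$$G_{c_i}(x)\leq2C_0\,w_i(x)^2\leq2^{i+1}C_0\sum_{j\neq i}2^{-j}w_i(x)w_j(x).$$
So $G_{c_i}$ is summable outside $A_i$, by \eqref{eq:overlap}. Lemma
\ref{lem:glue} now gives a conductance with values in $\set{1/N,1}$ which has
infinitely many linearly independent bounded harmonic functions. Multiplying it
by $N$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qi}]
Apply Remark \ref{rem:unweighted} to the conductance of Theorem
\ref{thm:main1}.
\end{proof}

\section{Stably Liouville graphs which are nearly nonamenable}\label{sec:sharp}

The examples are slowed down versions of the graph in \cite{BK10}. We use the
existence of expanders \cite{HLW06}. There are $d_0$ and $\gamma>0$, and graphs
$Y_j$ with $2^j$ vertices and degree at most $d_0$ for all $j\geq0$, such that
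$\abs{\pa A}\geq\gamma\abs A$ whenever $A$ contains at most half of $Y_j$. By
Cheeger's inequality they satisfy, with $C$ independent of $j$,
\begin{equation}\label{eq:poincare}
\sum_{x\in Y_j}\bigl(f(x)-\bar f\,\bigr)^2\leq
C\sum_{xy\in E(Y_j)}\bigl(f(x)-f(y)\bigr)^2,
\end{equation}
where $\bar f$ is the mean of $f$.

Let $n_0\leq n_1\leq\cdots$ be positive integers. Let the \emph{levels}
$V_0,V_1,\dots$ consist of $n_0$ copies of $Y_0$, followed by $n_1$ copies of
$Y_1$, and so on. For each $n$ choose a map $V_{n+1}\to V_n$ which is bijective
or exactly two-to-one, and join each vertex to its image. Call the resulting
graph $X$. Its degree is at most $D_0=d_0+3$.

\begin{lemma}\label{lem:sharp_iso}
There is an absolute constant $C$ such that for each finite nonempty $A$ we
have $\abs A\leq Cn_j\abs{\pa A}$ for some $j$ with $2^j<2\abs A$.
\end{lemma}

\begin{proof}
If $A$ contains at most half of every level, then
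$\abs{\pa A}\geq\gamma\abs A$ and we take $j=0$. Otherwise let $V_n$ be the
last level of which $A$ contains more than half, and write $\abs{V_n}=2^j$. If
$A$ contains more than $3/4$ of $V_n$, then at least $\abs{V_{n+1}}/4$ edges
between $V_n$ and $V_{n+1}$ lie in $\pa A$. If not, then at least
$\gamma\abs{V_n}/4$ edges inside $V_n$ lie in $\pa A$. In both cases
$2^j\leq C\abs{\pa A}$. The part of $A$ in the levels up to $n$ has at most
$2n_j2^j$ vertices, and the remaining part has at most $\abs{\pa A}/\gamma$.
\end{proof}

\begin{lemma}\label{lem:sharp_growth}
Let $Y$ be a graph of bounded degree, $q:Y\to X$ a quasi-isometry, and $c$ a
conductance on $Y$. There is $\theta>0$, depending only on the degree of $Y$,
the quasi-isometry constants and $\sup c/\inf c$, such that if $(Y,c)$ is not
Liouville then $\abs{V_0\cup\dots\cup V_n}\geq e^{\theta n}$ for all large $n$.
\end{lemma}

\begin{proof}
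Let $u$ be bounded, harmonic and nonconstant. Let $\Omega_n$ be the preimage of
$V_0\cup\dots\cup V_n$ under $q$, and let $E_n$ be the energy of $u$ on the
edges with both ends in $\Omega_n$. For any constant $m$, summing
$(u-m)\Lap_cu$ over $\Omega_n$ gives
\begin{equation}\label{eq:parts}
E_n=\sum_{xy\in\pa\Omega_n,\ x\in\Omega_n}
c(xy)\bigl(u(x)-m\bigr)\bigl(u(y)-u(x)\bigr).
\end{equation}
Let $p:X\to Y$ be a quasi-inverse of $q$, and take for $m$ the mean of
$u\circ p$ on $V_n$. Each vertex $x$ occurring in \eqref{eq:parts} is joined to
$p(V_n)$ by a path of bounded length. The images under $p$ of adjacent vertices
of $V_n$ are also joined by paths of bounded length. Each edge of $Y$ lies on a
bounded number of these paths. For some fixed $k$, all the paths and all the
edges of $\pa\Omega_n$ lie in $\Omega_{n+k}\setminus\Omega_{n-k}$. So
\eqref{eq:poincare} and the Cauchy--Schwarz inequality bound the right side of
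\eqref{eq:parts}, and we get
$$E_{n-k}\leq E_n\leq C\,(E_{n+k}-E_{n-k})\quad\text{for }n\geq k.$$
Here $C$ and $k$ depend only on the quantities named in the lemma. Thus
$E_{n+k}\geq(1+1/C)E_{n-k}$. Since $u$ is nonconstant, $E_n$ grows
exponentially at a rate depending only on $C$ and $k$. Since $u$ is bounded,
$E_n$ is at most a constant multiple of $\abs{V_0\cup\dots\cup V_n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For a), take $n_0=1$ and $n_j=\lfloor1/\varphi(2^{j-1})\rfloor$ for $j\geq1$.
If $2^j<2\abs A$, then $n_j\leq1/\varphi(\abs A)$, so Lemma \ref{lem:sharp_iso}
gives the isoperimetric inequality. Since $n_j\to\infty$, the quantity
$\abs{V_0\cup\dots\cup V_n}$ grows subexponentially. Hence $X$ is stably
Liouville by Lemma \ref{lem:sharp_growth}.

For b), let all the $n_j$ be equal to one integer $\ell$. Then $X$ is
nonamenable by Lemma \ref{lem:sharp_iso}, and
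$\abs{V_0\cup\dots\cup V_n}\leq2\ell\,2^{n/\ell}$. Apply Lemma
\ref{lem:sharp_growth} with $Y=X$. The number $\theta$ depends on $N$ but not
on $\ell$, so it suffices to take $\ell>(\log2)/\theta$.
\end{proof}

\section{Small perturbations}\label{sec:small}

We now assume the hypotheses of Theorem \ref{thm:main2}, normalize $H(o)=0$,
and fix $\kappa$. Constants may depend on $D,L,a,\beta,\kappa$. Let
$\mathcal K=[1-\kappa,1+\kappa]^E$, with the product topology.

\begin{lemma}\label{lem:cont}
Every $c\in\mathcal K$ is transient, and $\abs{\set{G_c>t}}\leq Ct^{-4}$ for
all $t>0$. For each $x$, the map $c\mapsto G_c(x)$ is continuous on
$\mathcal K$.
\end{lemma}

\begin{proof}
By \eqref{eq:iso} we have $\abs{A}^{3/4}\leq C\abs{\pa A}$. The coarea formula
gives $\norm f_{4/3}\leq C\sum_{xy\in E}\abs{f(x)-f(y)}$ for finitely supported
$f$. Applying this to $\abs f^3$ and using the Cauchy--Schwarz inequality, we
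get
$$\norm f_4^2\leq C\,\En_c(f,f).$$
Hence the completion $\mathcal D$ of the finitely supported functions in the
energy norm lies in $\ell^4(V)$. As a set, $\mathcal D$ does not depend on $c$.
By \eqref{eq:green}, the functions $G_{c,\Omega}$ are orthogonal projections of
the vector which represents $f\mapsto f(o)$. So $G_c$ is this vector:
\begin{equation}\label{eq:riesz}
\En_c(G_c,f)=f(o)\quad\text{for all }f\in\mathcal D.
\end{equation}
Taking $f=G_c$ gives $\norm{G_c}_4^2\leq CG_c(o)\leq C\norm{G_c}_4$, and the
bound on the level sets follows. Subtracting \eqref{eq:riesz} for $c$ and $c'$,
and taking $f=G_{c'}-G_c$, we find
$$\En_{c'}(f,f)\leq C\sum_{xy\in E}
\bigl(c(xy)-c'(xy)\bigr)^2\bigl(G_c(x)-G_c(y)\bigr)^2 .$$
By dominated convergence this tends to $0$ as $c'\to c$.
\end{proof}

We look for a walk which favors exactly those edges on which its own current
flows toward larger values of $H$.

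\begin{lemma}\label{lem:fixed}
There is $c:E\to\set{1-\kappa,1+\kappa}$ such that
\begin{equation}\label{eq:bang}
c(xy)=1+\kappa\sgn\bigl(H(y)-H(x)\bigr)
\quad\text{whenever $x\sim y$ and }G_c(x)>G_c(y).
\end{equation}
\end{lemma}

\begin{proof}
For $c\in\mathcal K$, let $\Phi(c)$ be the set of $c'\in\mathcal K$ which take
the value $1+\kappa\sgn(H(y)-H(x))$ on every edge $xy$ with $G_c(x)>G_c(y)$.
This set is nonempty and convex, and the graph of $\Phi$ is closed by Lemma
\ref{lem:cont}. The Kakutani--Fan--Glicksberg theorem \cite{Gli52} states that
such a correspondence on a compact convex subset of a locally convex Hausdorff
space has a point $c\in\Phi(c)$. This $c$ satisfies \eqref{eq:bang}. By
\eqref{eq:riesz}, changing $c$ on the edges where $G_c(x)=G_c(y)$ does not
change $G_c$. So we may set $c=1+\kappa$ on those edges.
\end{proof}

\begin{proposition}\label{prop:drift}
If $c\in\mathcal K$ satisfies \eqref{eq:bang}, then
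$\sum_{H(x)\leq0}G_c(x)<\infty$.
\end{proposition}

\begin{proof}
Write $G=G_c$. For $0<t<G(o)$, the set $U_t=\set{G>t}$ is finite and contains
$o$. We write the edges of $\pa U_t$ as $xy$ with $x\in U_t$. Let
$0<\lambda\leq1/L$ and $w=e^{-\lambda H}$. Put
$$S(t)=\sum_{x\in U_t}w(x),\qquad W(t)=\sum_{xy\in\pa U_t}w(x),\qquad
M(t)=1-\En_c\bigl((G-t)_+,w\bigr).$$
The function $M$ is continuous and locally piecewise linear, and $M(t)\to1$ as
$t\to G(o)$. Away from a discrete set of $t$,
\begin{equation}\label{eq:Mprime}
M'(t)=\sum_{xy\in\pa U_t}c(xy)\bigl(w(x)-w(y)\bigr).
\end{equation}
Summing by parts, and using $\Lap_cG=\one_o$ and $w(o)=1$, we also have
$$M(t)=\sum_{xy\in\pa U_t}c(xy)
\Bigl[\bigl(t-G(y)\bigr)w(x)+\bigl(G(x)-t\bigr)w(y)\Bigr].$$
On these edges $G(x)\leq Ct$ by \eqref{eq:harnack}, and $w(y)\leq3w(x)$.
Therefore
\begin{equation}\label{eq:Mupper}
0<M(t)\leq C_1\,t\,W(t).
\end{equation}

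On $\pa U_t$ we have $G(x)>G(y)$, and $w(x)-w(y)$ has the same sign as
$H(y)-H(x)$. So \eqref{eq:bang} turns \eqref{eq:Mprime} into
$$M'(t)=\sum_{x\in U_t}\sum_{y\sim x}\bigl(w(x)-w(y)\bigr)
+\kappa\sum_{xy\in\pa U_t}\abs{w(x)-w(y)} .$$
Since $H$ is harmonic for simple random walk, and $e^{-s}\leq1-s+s^2$ for
$\abs s\leq1$, the inner sum is at least $-DL^2\lambda^2w(x)$. Since
$1\leq\abs{H(x)-H(y)}\leq L$, on every edge we have
$$\tfrac13\lambda\,w(x)\leq\abs{w(x)-w(y)}\leq2L\lambda\,w(x).$$
Hence
\begin{equation}\label{eq:Mlower}
M'(t)\geq\tfrac13\kappa\lambda\,W(t)-DL^2\lambda^2S(t).
\end{equation}

Let $k$ be a large integer and suppose $t\geq2^{-k-1}$. By Lemma \ref{lem:cont}
and \eqref{eq:iso}, every $A\subset U_t$ satisfies
$\abs A\leq C_2k^\beta\abs{\pa A}$. Applying this to the level sets of
$w\one_{U_t}$ gives
$$S(t)\leq C_2k^\beta\bigl(W(t)+DL\lambda\,S(t)\bigr).$$
Now take $\lambda=\eta k^{-\beta}$, where $\eta>0$ is independent of $k$ and so
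small that $\eta L\leq1$ and $2C_2DL^2\eta\leq\kappa/6$. Then the last
inequality and \eqref{eq:Mlower} yield
\begin{equation}\label{eq:key}
S(t)\leq2C_2k^\beta\,W(t)\quad\text{and}\quad
M'(t)\geq\tfrac16\kappa\lambda\,W(t)\qquad\text{for }2^{-k-1}\leq t<G(o).
\end{equation}
Together with \eqref{eq:Mupper} this gives
$(\log M)'(t)\geq\kappa\lambda/(6C_1t)$. We integrate from $2^{-k}$ to $G(o)$,
and use $G(o)\geq1/(2D)$. For some $\eta'>0$ we obtain
$$M(2^{-k})\leq C\exp\bigl(-\eta'k^{1-\beta}\bigr).$$
By \eqref{eq:key} we also have $S(t)\leq Ck^{2\beta}M'(t)$. Since $S$ is
nonincreasing and $M>0$,
$$2^{-k-1}S(2^{-k})\leq\int_{2^{-k-1}}^{2^{-k}}S(t)\,dt
\leq Ck^{2\beta}M(2^{-k}).$$
Finally, $w\geq1$ on $\set{H\leq0}$. Thus the sum of $G$ over the vertices with
$H\leq0$ and $2^{-k}<G\leq2^{1-k}$ is at most
$$2^{1-k}S(2^{-k})\leq Ck^{2\beta}\exp\bigl(-\eta'k^{1-\beta}\bigr).$$
This is summable in $k$ because $\beta<1$. The small values of $k$ account for
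only finitely many vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Apply Lemma \ref{lem:fixed} and Proposition \ref{prop:drift} to $H$ and to
$-H$. We get conductances $c_+$ and $c_-$ with values in
$\set{1-\kappa,1+\kappa}$, whose Green functions are summable outside
$\set{H>0}$ and $\set{H<0}$ respectively. Lemma \ref{lem:glue} gives a
conductance with the same two values and with two linearly independent bounded
harmonic functions.
\end{proof}

\section{Application to the lamplighter group}\label{sec:lamp}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Let $H:\Gamma\to\Z$ be a surjective homomorphism, and let $S_0$ be a finite
generating set. Choose $t\in\Gamma$ with $H(t)>\max_{s\in S_0}\abs{H(s)}$. Let
$S$ consist of $t$, the elements $st$ for $s\in S_0$, and their inverses. Then
$S$ generates $\Gamma$ and $H$ does not vanish on $S$. Since $S$ is symmetric,
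$H$ is harmonic on the Cayley graph of $S$. So Theorem \ref{thm:main2} applies
to this graph.

For the last claim take $\kappa=1/2$. The conductance is then proportional to
one with values in $\set{1,3}$. Apply Remark \ref{rem:unweighted}, and recall
that all Cayley graphs of $\Gamma$ are quasi-isometric.
\end{proof}

We return to Example \ref{ex:lamp}. An element of $\Gamma=\Z_2\wr\Z^2$ is a
pair consisting of a finite set of lit lamps in $\Z^2$ and a position
$(x_1,x_2)$. Let $t_1,t_2$ be the unit translations, and let $s$ switch the
lamp at the current position. The set
$$S=\set{t_1,\ t_2t_1,\ st_1}^{\pm1}$$
generates $\Gamma$, and the homomorphism $H=x_1$ is equal to $\pm1$ on $S$.
Erschler \cite{Ers03} proved that the F\o lner function of $\Gamma$ is
equivalent to $\exp(r^2)$, which means that \eqref{eq:iso} holds with
$\beta=1/2$. So the Cayley graph of $S$ is Liouville by \cite{KV83}, while for
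every $\kappa>0$ Theorem \ref{thm:main2} gives conductances $1\pm\kappa$ on it
which are not Liouville.

For the group $\Z_2\wr\Z$ the corresponding exponent is $\beta=1$, and the
series at the end of the proof of Proposition \ref{prop:drift} diverges. We do
not know whether this group is stably Liouville.

\begin{thebibliography}{BS96b}

\bibitem[Agm82]{Agm82}
S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order
elliptic equations}, Math. Notes 29, Princeton Univ. Press, 1982.

\bibitem[AM93]{AM93}
M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at
extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157}
(1993), 245--278.

\bibitem[Anc88]{Anc88}
A.~Ancona, \emph{Positive harmonic functions and hyperbolicity}, Potential
theory: surveys and problems, Lecture Notes in Math. 1344, Springer, 1988,
1--23.

\bibitem[Ben91]{Ben91}
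I.~Benjamini, \emph{Instability of the Liouville property for quasi-isometric
graphs and manifolds of polynomial volume growth}, J. Theoret. Probab.
\textbf{4} (1991), 631--637.

\bibitem[Ben13]{Ben13}
I.~Benjamini, \emph{Coarse geometry and randomness}, Lecture Notes in Math.
2100, Springer, 2013.

\bibitem[BK05]{BK05}
I.~Benjamini and G.~Kozma, \emph{A resistance bound via an isoperimetric
inequality}, Combinatorica \textbf{25} (2005), 645--650.

\bibitem[BK10]{BK10}
I.~Benjamini and G.~Kozma, \emph{Nonamenable Liouville graphs}, arXiv preprint,
2010.

\bibitem[BS96a]{BS96}
I.~Benjamini and O.~Schramm, \emph{Harmonic functions on planar and almost
planar graphs and manifolds, via circle packings}, Invent. Math. \textbf{126}
(1996), 565--587.

\bibitem[BS96b]{BS96b}
I.~Benjamini and O.~Schramm, \emph{Percolation beyond $\Z^d$, many questions
and a few answers}, Electron. Comm. Probab. \textbf{1} (1996), 71--82.

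\bibitem[BS97]{BS97}
I.~Benjamini and O.~Schramm, \emph{Every graph with a positive Cheeger constant
contains a tree with a positive Cheeger constant}, Geom. Funct. Anal.
\textbf{7} (1997), 403--419.

\bibitem[CM07]{CM07}
C.~Connell and R.~Muchnik, \emph{Harmonicity of quasiconformal measures and
Poisson boundaries of hyperbolic spaces}, Geom. Funct. Anal. \textbf{17}
(2007), 707--769.

\bibitem[Del97]{Del97}
T.~Delmotte, \emph{In\'egalit\'e de Harnack elliptique sur les graphes},
Colloq. Math. \textbf{72} (1997), 19--37.

\bibitem[Ers03]{Ers03}
A.~Erschler, \emph{On isoperimetric profiles of finitely generated groups},
Geom. Dedicata \textbf{100} (2003), 157--171.

\bibitem[Gli52]{Gli52}
I.~L. Glicksberg, \emph{A further generalization of the Kakutani fixed point
theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc.
\textbf{3} (1952), 170--174.

\bibitem[HLW06]{HLW06}
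S.~Hoory, N.~Linial and A.~Wigderson, \emph{Expander graphs and their
applications}, Bull. Amer. Math. Soc. \textbf{43} (2006), 439--561.

\bibitem[KV83]{KV83}
V.~A. Kaimanovich and A.~M. Vershik, \emph{Random walks on discrete groups:
boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem[Lyo87]{Lyo87}
T.~Lyons, \emph{Instability of the Liouville property for quasi-isometric
Riemannian manifolds and reversible Markov chains}, J. Differential Geom.
\textbf{26} (1987), 33--66.

\bibitem[MR02]{MR02}
M.~Molloy and B.~Reed, \emph{Graph colouring and the probabilistic method},
Springer, 2002.

\bibitem[MT97]{MT97}
F.~Murat and L.~Tartar, \emph{Calculus of variations and homogenization},
Topics in the mathematical modelling of composite materials, Birkh\"auser,
1997, 139--173.

\bibitem[Why99]{Why99}
K.~Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the von Neumann
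conjecture}, Duke Math. J. \textbf{99} (1999), 93--112.

\end{thebibliography}

\end{document}
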